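\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}

\begin{document}
\title{Symmetry breaking in the short-time large deviations\\ of the stationary KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the variational problem which governs short-time large deviations of the height in the Kardar--Parisi--Zhang (KPZ) equation with Brownian initial data.
In 2016 Janas, Kamenev and Meerson predicted that its minimizer loses the mirror symmetry when the height at the origin exceeds a critical value.
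We prove this prediction and find the number of minimizers for every height $H$ and every observation point $L$: there are exactly two if $L=0$ and $H>H_c\approx1.8532$, and exactly one otherwise.
We also compute the rate function for $L=0$, and for all $L$ when $H>0$, and show that the transition is of second order in $H$ and of first order in $L$.
The proof combines the inverse scattering transform for the Euler--Lagrange system with a monotonicity property which determines the whole discrete spectrum.
\end{abstract}

\section{Introduction}\label{intr}

We study the KPZ equation \cite{KPZ} started from its stationary state,
\begin{subequations}\label{kpz}
\begin{align}
&\partial_T\mathsf h=\partial_X^2\mathsf h+(\partial_X\mathsf h)^2+\sqrt2\,\xi,\quad T>0,\ X\in\R,\\
&\mathsf h(0,X)=B(X).
\end{align}
\end{subequations}
Here $\xi$ is the space-time white noise and $B$ is an independent standard two-sided Brownian motion with $B(0)=0$.
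As usual, $\mathsf h=\log Z$, where $Z$ is the It\^o solution of $\partial_TZ=\partial_X^2Z+\sqrt2\,\xi Z$.

For small $T$, the probability that $\mathsf h(T,L\sqrt T)$ is close to a given number $H$ behaves like $\exp(-\Phi(H,L)/\sqrt T)$, see Theorem \ref{th-ldp} below.
To define $\Phi$, let $\mathcal X$ be the real Hilbert space of pairs $u=(\rho,h)$ such that $\rho\in L^2((0,1)\times\R)$, $h$ is locally absolutely continuous, $h(0)=0$ and $h'\in L^2(\R)$.
Its norm is given by the action
\[
\A(u)=\tfrac12\|u\|^2=\tfrac14\|\rho\|_{L^2}^2+\tfrac12\|h'\|_{L^2}^2 .
\]
For $u\in\mathcal X$ let $q(t,x)$ solve
\begin{equation}\label{heat}
q_t=q_{xx}+\rho q,\qquad q(0,x)=e^{h(x)},
\end{equation}
and put $F(u)=F_L(u)=\log q(1,L)$. Then
\begin{equation}\label{var}
\Phi(H,L)=\inf\{\A(u):\ u\in\mathcal X,\ F_L(u)=H\}.
\end{equation}
A minimizer describes the most likely noise and the most likely initial profile which produce the height $H$.
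The reflection $x\mapsto-x$ changes $L$ to $-L$, so we assume $L\geq0$ unless stated otherwise.
For $L=0$ this reflection is a symmetry of the problem.

The study of problems like \eqref{var} is known as the weak noise theory \cite{KK07,MKV16}.
Janas, Kamenev and Meerson \cite{JKM16} found, numerically and by asymptotic arguments, that for $L=0$ the even optimal path is replaced at a critical height by two asymmetric ones, and that the second derivative of $\Phi$ jumps there.
Krajenbrink and Le Doussal \cite{KL17} computed the critical value $H_c$ and two analytic continuations of the rate function beyond it.
Smith, Kamenev and Meerson \cite{SKM18} described the transition by a Landau theory, with the order parameter $h(+\infty)-h(-\infty)$ and with $L$ as the external field.
The asymmetric paths were observed in simulations in \cite{HMS21}.
In \cite{KL21,KL22} the Euler--Lagrange equations were solved by the inverse scattering transform (IST).
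In particular, \cite{KL22} contains, at a physical level of rigor, the case $L=0$ of our relation \eqref{det}, as well as the choices of discrete spectrum which give the symmetric and the asymmetric branches.

On the mathematical side, Lin and Tsai \cite{LT21} proved the short-time large deviation principle for deterministic initial data.
For the narrow wedge data, the deep upper tail was analyzed in \cite{GLT23}.
Tsai \cite{T23} justified the IST approach for a class of deterministic data and solved the narrow wedge problem explicitly.
To our knowledge, the transition in \eqref{var} has not been proved.
The difficulty is that the problem is not convex for $H>0$.
The product of the two spectral functions has infinitely many zeros, which can be shared between the factors in infinitely many ways.
Exhibiting some solutions of the Euler--Lagrange equations therefore does not identify the minimizers.

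In this paper we find all minimizers of \eqref{var}.
We prove that there are exactly two of them on the half-line $\{L=0,\ H>H_c\}$, and exactly one for any other $(H,L)\in\R^2$.
The critical value is
\begin{equation}\label{Hc}
H_c=1+2\log m_c\approx1.8532,\qquad
m_c=1+\sum_{n=1}^\infty\frac{n^{n-3/2}e^{-n}}{2\,\Gamma(n+\frac12)}\approx1.5320,
\end{equation}
in agreement with \cite{KL17}.
We also obtain one parametric formula for $\Phi$ valid for all $H>0$ and $L\ge0$.

The main observation is that for $H>0$ the spectral functions of any critical point are expressed through the Laplace transforms of the decreasing functions $e^{-h(\pm x)}$, $x>0$.
Hence each of them has exactly one zero in the right half-plane, and this zero is real.
This leaves finitely many branches of candidates.
We choose between them by a reflection inequality if $L>0$, and by comparing the actions if $L=0$.

Section \ref{ist} develops the IST for the critical points of \eqref{var}.
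In Section \ref{min} we treat the cases $H\le0$ (Theorem \ref{th-low}), $H>0$, $L>0$ (Theorem \ref{th-L}) and $H>0$, $L=0$ (Theorem \ref{th-main}, our main result).
The singularities of $\Phi$ are described in Corollary \ref{cor}.
In Section \ref{ldp} we return to the stochastic equation \eqref{kpz}.
The parabolic estimates are collected in the appendices.

\section{IST method for the optimal paths}\label{ist}

Below $C$ and $c$ are positive constants which may change from line to line, and $G_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$.

\subsection{Critical points}

The fundamental solution of \eqref{heat} is defined by the series
\begin{equation}\label{K}
K_\rho(t,x;s,y)=\sum_{n=0}^\infty\ \int\limits_{s<t_1<\dots<t_n<t}\int\limits_{\R^n}
\prod_{j=0}^nG_{t_{j+1}-t_j}(x_{j+1}-x_j)\prod_{j=1}^n\rho(t_j,x_j)\,dx_j\,dt_j,
\end{equation}
where $(t_0,x_0)=(s,y)$ and $(t_{n+1},x_{n+1})=(t,x)$.
By the solution of \eqref{heat} we mean $q(t,x)=\int K_\rho(t,x;0,y)e^{h(y)}dy$.

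\begin{definition}(Critical point)
A pair $u\in\mathcal X$ is a critical point with multiplier $m\in\R$ if $u=m\nabla F(u)$.
For such a pair we write
\begin{equation}\label{pz}
H=F(u),\qquad z=m^2e^{-H},\qquad p(t,x)=me^{-H}K_\rho(1,L;t,x).
\end{equation}
\end{definition}

The next two propositions are proved in Appendix \ref{AppA}.

\begin{proposition}\label{prop-F}
The functional $F$ is smooth, convex and weakly sequentially continuous, and $\nabla F$ does not vanish.
The infimum \eqref{var} is attained for every $H$ and is continuous in $H$.
Every minimizer is a critical point.
\end{proposition}

\begin{proposition}\label{prop-EL}
Let $u$ be a critical point with $m\neq0$. Then the following holds.
\begin{enumerate}
\item Equations: $\rho=2pq$, the functions $p$ and $q$ are smooth for $0<t<1$, and
\begin{equation}\label{nls}
q_t=q_{xx}+2pq^2,\qquad -p_t=p_{xx}+2p^2q.
\end{equation}
\item Initial condition: $w(x)=p(0,x)q(0,x)$ is continuous, has the sign of $m$, and
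\begin{equation}\label{hprime}
h'(x)=\int_x^{\pm\infty}w(y)\,dy\quad\text{for }\pm x>0,\qquad \int_\R w=m.
\end{equation}
Thus $h''=-w$ for $x\ne0$ and $h'(0+)-h'(0-)=m$. The number $H$ has the sign of $m$.
\item Decay: $q$ is continuous on $[0,1]\times\R$, $p$ is continuous on $[0,1)\times\R$, and, with $q_\pm=e^{h(\pm\infty)}$,
\[
|p(t,x)|\le CG_{1-t}(x-L),\qquad |q(t,x)-q_\pm|\le Ce^{-cx^2}\ \text{ for }\pm x\ge0.
\]
All derivatives of $p$ and $q$ are $O(e^{-cx^2})$, locally uniformly in $t\in(0,1)$.
\item End points: $|q_x|\le C(1-t)^{-1/4}$, and $q_x(t,x)\to(e^h)'(x)$ as $t\to0$ for $x\ne0$.
Moreover, $p(t,\cdot)-me^{-H}G_{1-t}(\cdot-L)\to0$ in $L^1(\R)$ as $t\to1$.
\end{enumerate}
\end{proposition}

The value $m=0$ corresponds to $u=0$ and $H=0$.
In the rest of this section $u$ is a critical point with $m\ne0$.

\subsection{Direct transform}

System \eqref{nls} is the compatibility condition $U_t-V_x+[U,V]=0$ of the Lax pair $\Psi_x=U\Psi$, $\Psi_t=V\Psi$ \cite{AKNS,KL21}, where
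\[
U=\begin{pmatrix}\lambda/2&-p\\ q&-\lambda/2\end{pmatrix},\qquad
V=\begin{pmatrix}-\lambda^2/2-pq&p_x+\lambda p\\ q_x-\lambda q&\lambda^2/2+pq\end{pmatrix}.
\]
Let $U_\pm$ be the limits of $U$ as $x\to\pm\infty$. The limits of $V$ are then $-\lambda U_\pm$.
Put $\sigma_3=\operatorname{diag}(1,-1)$.
For $\lambda\neq0$ and $0\le t<1$ the $x$-equation has unique Jost solutions such that
\begin{equation}\label{jost}
\Psi_\pm(t,x,\lambda)=\begin{pmatrix}1&0\\ q_\pm/\lambda&1\end{pmatrix}e^{\lambda x\sigma_3/2}+O(e^{-cx^2}),\qquad x\to\pm\infty.
\end{equation}
Indeed, the leading term solves $\Psi_x=U_\pm\Psi$, and $e^{-xU_\pm}\Psi_\pm$ is found from a Volterra equation whose coefficient $e^{-xU_\pm}(U-U_\pm)e^{xU_\pm}$ has Gaussian decay.

The scattering matrix $S=\Psi_+^{-1}\Psi_-$ does not depend on $x$, and $\det S=1$.
By Item 3 of Proposition \ref{prop-EL}, it is continuous in $t\in[0,1)$ and smooth for $0<t<1$.
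The matrix $\partial_t\Psi_\pm-V\Psi_\pm$ solves the $x$-equation, and its behavior as $x\to\pm\infty$ shows that it equals $\frac{\lambda^2}2\Psi_\pm\sigma_3$.
Hence $S_t=\frac{\lambda^2}2[S,\sigma_3]$, and in particular
\begin{equation}\label{evol}
S_{11}(t,\lambda)=S_{11}(0,\lambda),\qquad S_{12}(t,\lambda)=e^{-\lambda^2t}S_{12}(0,\lambda).
\end{equation}

For $x\ge0$ put $g_\pm(x)=e^{-h(\pm x)}$, and define the spectral functions
\begin{equation}\label{a}
a_\pm(\lambda)=1-\frac m\lambda N_\pm(\lambda),\qquad N_\pm(\lambda)=1+\int_0^\infty e^{-\lambda x}g_\pm'(x)\,dx.
\end{equation}
Since $g_\pm'$ has Gaussian decay, $N_\pm$ is entire and bounded in every half-plane $\Re\lambda\ge d$.
The only pole of $a_\pm$ is $\lambda=0$. It is simple, with residue $-m/q_\pm$.
For $\Re\lambda>0$ we have
\begin{equation}\label{lap}
a_\pm(\lambda)=1-m\int_0^\infty e^{-\lambda x}g_\pm(x)\,dx.
\end{equation}

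\begin{proposition}\label{prop-det}(Determinant relation)
We have $S_{11}=a_+$ and
\begin{equation}\label{det}
a_+(\lambda)\,a_-(-\lambda)=1-\omega(\lambda),\qquad
\omega(\lambda):=z\lambda^{-2}e^{\lambda^2-L\lambda},\qquad\lambda\in\mathbb C\setminus\{0\}.
\end{equation}
\end{proposition}
\begin{proof}
Step 1: $t=0$. For a vector solution $\psi$ of the $x$-equation set
\[
\eta_1=e^{-\lambda x/2}\psi_2/q,\qquad \eta_2=e^{\lambda x/2}\bigl(q\psi_1-(\lambda+h')\psi_2\bigr).
\]
Since $q=e^h$ and $h''=-pq$, differentiation gives
\[
\eta_1'=e^{-\lambda x-h}\eta_2,\quad \eta_2'=0\quad(x\ne0),\qquad \eta_2(0+)-\eta_2(0-)=-m\,\eta_1(0).
\]
By \eqref{jost}, on the half-line $\pm x>0$ the first column of $\Psi_\pm$ has $\eta=(1/\lambda,0)$.
The second column has
\[
\eta_1=e^{-\lambda x-h(x)}+\int_x^{\pm\infty}e^{-\lambda y}(e^{-h})'(y)\,dy,\qquad \eta_2=-\lambda,
\]
so that $\eta_1(0)=N_\pm(\pm\lambda)$. Therefore
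\[
S(0,\lambda)=\begin{pmatrix}1/\lambda&N_+(\lambda)\\0&-\lambda\end{pmatrix}^{-1}
\begin{pmatrix}1&0\\-m&1\end{pmatrix}
\begin{pmatrix}1/\lambda&N_-(-\lambda)\\0&-\lambda\end{pmatrix}.
\]
Thus $S_{11}=a_+(\lambda)$, $S_{22}=a_-(-\lambda)$ and $S_{21}=m\lambda^{-2}$ at $t=0$.

Step 2: $t\to1$. Let $\lambda\ne0$ be imaginary, let $\psi$ be the second column of $\Psi_-$, and put $\chi=e^{\lambda x/2}\psi_2$.
Integrating the $x$-equation we get
\[
S_{12}=-\int_\R pe^{-\lambda x}\chi\,dx,\qquad
\chi(x)=1-\int_{-\infty}^xp(y)e^{-\lambda y}\chi(y)\int_y^xq(s)e^{\lambda s}\,ds\,dy.
\]
The inner integral is bounded by $C|x-y|\le C(1+|x-L|)(1+|y-L|)$.
Gronwall's inequality and the bound on $p$ give $|\chi(x)|\le C(1+|x-L|)$ uniformly in $t$.
Substituting this back, we find $|\chi(x)-1|\le C(|x-L|+\sqrt{1-t})$.
Hence $\int|p||\chi-1|\,dx\to0$, and $S_{12}(t,\lambda)\to-me^{-H-L\lambda}$ by Item 4 of Proposition \ref{prop-EL}.

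By \eqref{evol}, $S_{12}(0,\lambda)=-me^{-H}e^{\lambda^2-L\lambda}$.
Now $\det S(0,\lambda)=1$ is \eqref{det} for imaginary $\lambda$, and the identity extends by analyticity.
\end{proof}

\begin{proposition}\label{prop-cons}(Conservation laws and the action)
As $\lambda\to+\infty$,
\begin{equation}\label{exp}
\log a_+(\lambda)=-I_1\lambda^{-1}-I_2\lambda^{-2}-I_3\lambda^{-3}+O(\lambda^{-4}),
\end{equation}
where, for every $t\in(0,1)$,
\[
I_1=\int pq\,dx,\qquad I_2=-\int pq_x\,dx,\qquad I_3=\int(pq_{xx}+p^2q^2)\,dx.
\]
Moreover,
\begin{equation}\label{action}
m=I_1,\qquad \A(u)=2I_3-LI_2.
\end{equation}
\end{proposition}
\begin{proof}
Fix $t\in(0,1)$. For large $\lambda>0$ the equation
\[
r(x)=\int_0^\infty e^{-\lambda y}(q+pr^2)(x-y)\,dy
\]
has a solution $r=O(\lambda^{-1})$ in $L^\infty(\R)$, by contraction. It satisfies $r'=q-\lambda r+pr^2$.
Hence $\exp(\lambda x/2-\int_{-\infty}^xpr)\,(1,r)^T$ solves the $x$-equation.
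Its behavior at $-\infty$ identifies it with the first column of $\Psi_-$, and so $\log a_+=-\int pr\,dx$.
Integration by parts gives, uniformly in $x$,
\[
r=q\lambda^{-1}-q_x\lambda^{-2}+(q_{xx}+pq^2)\lambda^{-3}+O(\lambda^{-4}).
\]
This proves \eqref{exp}, and $I_1=m$ follows from \eqref{a}.

System \eqref{nls} implies $(pq_x)_t=(pq_{xx}-p_xq_x+p^2q^2)_x$.
Thus $J(t)=\int xpq_x\,dx$ satisfies
\[
J'(t)=-2I_3+\int p^2q^2\,dx=-2I_3+\frac14\int\rho^2\,dx.
\]
By Proposition \ref{prop-EL}, $J(0+)=\int xwh'\,dx=\frac12\|h'\|_{L^2}^2$.
Also $\int(x-L)pq_x\,dx=O((1-t)^{1/4})$, so $J(1-)=-LI_2$.
Integration over $(0,1)$ gives \eqref{action}.
\end{proof}

We now determine the discrete spectrum.

\begin{proposition}\label{prop-zeros}(Zeros of $a_\pm$)
\begin{enumerate}[(i)]
\item If $m>0$, then $a_\pm$ has exactly one zero $\kappa_\pm$ in $\Re\lambda\ge0$. It is simple and positive, and
\begin{equation}\label{kpm}
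\kappa_+^2e^{-\kappa_+^2+L\kappa_+}=z=\kappa_-^2e^{-\kappa_-^2-L\kappa_-}.
\end{equation}
\item If $m<0$ and $L=0$, then $a_\pm$ has no zeros in $\Re\lambda\ge0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) By \eqref{hprime}, $g_\pm'<0$. Hence \eqref{a} can be written as
\[
\frac{1-a_\pm(\lambda)}m=\frac{g_\pm(\infty)}\lambda+\int_0^\infty|g_\pm'(s)|\int_0^se^{-\lambda y}\,dy\,ds.
\]
Let $\lambda=x+\I k$ with $x\ge0$ and $k>0$.
The first term has a negative imaginary part.
The imaginary part of the inner integral is $-\int_0^se^{-xy}\sin ky\,dy$.
It is nonpositive, because $e^{-xy}$ is nonincreasing and $\int_0^{s'}\sin ky\,dy\ge0$ for all $s'>0$.
So all zeros in $\Re\lambda\geq0$ are real.
On $(0,\infty)$ the function \eqref{lap} has a positive derivative and increases from $-\infty$ to $1$.
Relations \eqref{kpm} follow from \eqref{det} at $\lambda=\kappa_+$ and $\lambda=-\kappa_-$.

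(ii) For every $m\le0$ the functional $\A-mF$ is strongly convex, so it has exactly one critical point $u_m$.
Monotonicity of $\nabla F$ gives $\|u_m-u_{m'}\|\le|m-m'|\,\|\nabla F(u_{m'})\|$.
Thus $u_m$ is continuous in $m$, and $u_0=0$.
By \eqref{pz}, \eqref{hprime} and the bound \eqref{two} of Appendix \ref{AppA}, the function $g_\pm'\in L^1(0,\infty)$ is continuous in $m$ and tends to $0$ as $m\to0$.

Consider the entire function $\lambda a_\pm(\lambda)=\lambda+|m|N_\pm(\lambda)$.
It does not vanish at $0$, nor elsewhere on the imaginary axis, where $1-\omega(\I k)=1+zk^{-2}e^{-k^2}>0$.
Its zeros in $\Re\lambda>0$ satisfy $|\lambda+|m||\le|m|\,\|g_\pm'\|_{L^1}$.
By Rouch\'e's theorem their number does not depend on $m<0$.
It equals zero as soon as $\|g_\pm'\|_{L^1}<1$.
\end{proof}

\subsection{Inverse problem}

Relation \eqref{det} is a scalar Riemann--Hilbert problem. We solve it on a vertical line.

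\begin{lemma}\label{lem-WH}
Let $d\in\R$ and let $\alpha,\beta$ be meromorphic in $\mathbb C$.
Assume that, apart from the point $d$, the function $\alpha$ has no zeros or poles in $\Re\lambda\ge d$, and $\beta$ has none in $\Re\lambda\le d$.
Assume also that both are $1+O(\lambda^{-1})$ at infinity in these half-planes, and that $\Re(\alpha\beta)(d+\I k)>0$ for real $k\ne0$. Then
\[
\log\alpha(\lambda)=\frac1{2\pi}\int_\R\frac{\log(\alpha\beta)(d+\I k)}{\lambda-d-\I k}\,dk,\qquad\Re\lambda>d,
\]
with the principal branch under the integral.
\end{lemma}
\begin{proof}
Take the branches of $\log\alpha$ and $\log\beta$ which vanish at infinity.
They have at most a logarithmic singularity at $d$.
Their sum is the principal value of $\log(\alpha\beta)$ on each of the two halves of the line, by continuity from infinity.
By Cauchy's formula, $\log\alpha$ contributes $\log\alpha(\lambda)$ to the integral, and $\log\beta$ contributes zero.
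\end{proof}

\begin{lemma}\label{lem-strip}
Let $z=\kappa^2e^{-\kappa^2-L\kappa}$ for some $\kappa>0$.
Then the equation $\omega(\lambda)=1$ has one or two positive roots, and the smallest of them, $\mu$, satisfies $\mu\le1$.
It has no non-real roots in the strip $0\le\Re\lambda\le1$.
\end{lemma}
\begin{proof}
We have $z\le e^{-1}$ and $zL^2\le4e^{-2}$.
The function $x^2e^{-x^2+Lx}$ is strictly log-concave on $(0,\infty)$, vanishes at both ends, and is at least $z$ at $x=1$. This gives the first claim.

Let $\omega(\lambda)=1$ with $\lambda=x+\I k$, $0\le x\le1$, $k>0$.
Taking moduli, we get $|\lambda|^2<ez\le1$, and hence $kL<2$.
Taking arguments, we get $\theta:=\arg\lambda-xk+Lk/2\in\pi\mathbb Z$.
But $\arg\lambda\ge k/|\lambda|>xk$, so $0<\theta<\pi/2+1$, a contradiction.
\end{proof}

\begin{proposition}\label{prop-trace}(Trace formulas)
Let either $m>0$, or $m<0$ and $L=0$. Put
\[
d=\mu,\quad b(\lambda)=\frac{\lambda(\lambda-\kappa_+)}{(\lambda+\kappa_-)(\lambda-\mu)}\quad\text{if }m>0,\qquad\quad
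d=0,\quad b=1\quad\text{if }m<0.
\]
Then, with $\zeta=d+\I k$,
\begin{equation}\label{trace}
a_+(\lambda)=b(\lambda)\exp\left\{\frac1{2\pi}\int_\R\frac{\log(1-\omega(\zeta))}{\lambda-\zeta}\,dk\right\},\qquad\Re\lambda>d.
\end{equation}
Let $W_j=-\frac1{2\pi}\int_\R\zeta^{j-1}\log(1-\omega(\zeta))\,dk$. For $j=1,2,3$ we have
\begin{equation}\label{Ij}
I_j=W_j+\frac{\kappa_+^j-\mu^j-(-\kappa_-)^j}j\quad\text{if }m>0,\qquad\quad I_j=W_j\quad\text{if }m<0.
\end{equation}
For a given $L$, a critical point with $m>0$ is uniquely determined by $(\kappa_+,\kappa_-)$.
\end{proposition}
\begin{proof}
We apply Lemma \ref{lem-WH} to $\alpha=a_+/b$ and $\beta(\lambda)=b(\lambda)a_-(-\lambda)$.
For $m<0$ its assumptions follow from Proposition \ref{prop-zeros}(ii).

Let $m>0$. By \eqref{kpm}, Lemma \ref{lem-strip} applies with $\kappa=\kappa_-$, and $\kappa_+\ge\mu$.
By Proposition \ref{prop-zeros}(i), $\alpha$ has the required property, and $\beta$ has no zeros or poles in $\Re\lambda\le0$.
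For $0<\Re\lambda\le\mu$, $\lambda\ne\mu$, we have $a_-(-\lambda)\ne0$ by \eqref{det} and Lemma \ref{lem-strip}.
Finally,
\begin{equation}\label{mod}
|\omega(\mu+\I k)|=\frac{\mu^2e^{-k^2}}{\mu^2+k^2}<1,\qquad k\ne0.
\end{equation}
This proves \eqref{trace}. Expanding it as $\lambda\to+\infty$ and comparing with \eqref{exp}, we get \eqref{Ij}.

The pair $(\kappa_+,\kappa_-)$ determines $z$ and $\mu$, then $a_+$ and $m=I_1$, and then $a_-$ by \eqref{det}.
The profile $h$ is recovered from \eqref{lap}, and $\rho$ from Proposition \ref{prop-uniq} in Appendix \ref{AppB}.
\end{proof}

\begin{remark}
No symmetry relates $a_+$ to $a_-$, so $\kappa_+$ and $\kappa_-$ may differ even if $L=0$.
Such unrelated pairs of zeros, and their removal by a rational factor, also occur in the IST for the nonlocal nonlinear Schr\"odinger equation \cite{AM16,RS22}.
\end{remark}

\section{Minimizers and the phase transition}\label{min}

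\subsection{Negative heights}

\begin{theorem}\label{th-low}(Uniqueness: $H\le0$)
For $H\le0$ and any $L$, problem \eqref{var} has exactly one minimizer.
For $L=0$ and $H<0$,
\[
\Phi(H,0)=\frac1\pi\int_\R k^2\log\Bigl(1+\frac{ze^{-k^2}}{k^2}\Bigr)dk,
\]
where $z>0$ is the unique solution of
\begin{equation}\label{Hlow}
e^{H/2}=\frac1{2\pi}\int_\R\log\Bigl(1+\frac{e^{-zk^2}}{k^2}\Bigr)dk.
\end{equation}
\end{theorem}
\begin{proof}
A minimizer $u$ has $m\le0$, so it is the only minimum point of the strongly convex functional $\A-mF$.
Any other minimizer gives the same value to this functional and therefore equals $u$.
For $L=0$, formulas \eqref{action} and \eqref{Ij} give $\A(u)=2W_3$ and $-\sqrt z\,e^{H/2}=W_1$.
After the substitution $k\to\sqrt z\,k$ the last relation becomes \eqref{Hlow}.
Its right-hand side decreases strictly from $1$ to $0$ as $z$ runs over $(0,\infty)$.
\end{proof}

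\subsection{The principal branch}

For $n\ge1$ put
\[
c_n(L)=\frac1{n\,(2n-1)!}\int_0^\infty x^{2n-1}G_n(x+nL)\,dx,
\]
so that
\begin{equation}\label{cn}
0<c_n(L)\le c_n(0)=\frac{n^{n-3/2}}{2\,\Gamma(n+\frac12)}=O(e^nn^{-3/2}).
\end{equation}
For $\kappa>0$ define
\begin{subequations}\label{branch}
\begin{align}
&z=\kappa^2e^{-\kappa^2-L\kappa},\qquad \mathsf m=\kappa+\sum_{n=1}^\infty c_n(L)z^n,\qquad \mathsf H(\kappa,L)=\log\frac{\mathsf m^2}z,\\
&\mathsf A(\kappa,L)=\frac23\kappa^3+\frac12L\kappa^2+\sum_{n=1}^\infty\Bigl(2-\frac1n\Bigr)c_n(L)z^n.
\end{align}
\end{subequations}
Here $z\le e^{-1}$, with equality only at $(\kappa,L)=(1,0)$.
By \eqref{cn} these functions are continuous, and $\mathsf H(1,0)=H_c$.

\begin{definition}(Principal critical point)
A critical point with $m>0$ is principal if $\kappa_+=\mu$.
\end{definition}

\begin{proposition}\label{prop-princ}
A principal critical point has $H=\mathsf H(\kappa_-,L)$ and $\A(u)=\mathsf A(\kappa_-,L)$.
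\end{proposition}
\begin{proof}
By \eqref{mod} we may expand the logarithm in $W_j$ and integrate termwise:
\begin{equation}\label{Wj}
W_j=\sum_{n=1}^\infty e_{n,j}\frac{z^n}n,\qquad
e_{n,j}(L)=\frac1{2\pi}\int_\R\zeta^{j-1-2n}e^{n(\zeta^2-L\zeta)}\,dk,\quad\zeta=d+\I k.
\end{equation}
The last integral does not depend on $d>0$.
We have $\frac1{2\pi}\int e^{n\zeta^2-x\zeta}dk=G_n(x)$ and $\zeta^{-r}=\int_0^\infty\frac{x^{r-1}}{(r-1)!}e^{-x\zeta}dx$. Hence
\begin{equation}\label{en}
e_{n,1}=nc_n,\qquad 0<e_{n,2}(L)\le e_{n,2}(0)=\frac{n^{n-1}}{2(n-1)!}.
\end{equation}
The $\zeta$-derivative of $\zeta^{1-2n}e^{n(\zeta^2-L\zeta)}$ has zero integral, which gives
\begin{equation}\label{rec}
2e_{n,3}-Le_{n,2}=(2n-1)c_n.
\end{equation}
It remains to substitute \eqref{Ij} with $\kappa_+=\mu$ into \eqref{action} and to use $e^H=m^2/z$.
\end{proof}

From now on $W_j=W_j(z,L)$ denotes the series \eqref{Wj}.
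Taking $d=1$ we see that $e_{n,j}=O(e^n)$ for each $j$, and $\partial_Le_{n,j}=-ne_{n,j+1}$.
So all our series are smooth for $z<e^{-1}$.
With $\ell=\log z$, differentiation of \eqref{branch} gives, for $(\kappa,L)\ne(1,0)$,
\begin{subequations}\label{diff}
\begin{align}
\label{dH}
\mathsf m\,d\mathsf H&=(2\kappa^2+L\kappa)\,d\kappa+\kappa^2\,dL+2\,dW_1-W_1\,d\ell,\\
\label{dA}
d\mathsf A&=\mathsf m\,d\mathsf H+\bigl(W_2-\tfrac12\kappa^2\bigr)\,dL.
\end{align}
\end{subequations}
For fixed $L$ we have $2\,dW_1-W_1\,d\ell=Y_L(z)\,d\ell$, where
\[
Y_L(z)=\sum_{n=1}^\infty(2n-1)c_n(L)z^n.
\]
For $0<z\le e^{-1}$ let $\kappa_0(z)\le1\le\kappa_1(z)$ be the positive roots of $\kappa^2e^{-\kappa^2}=z$.

\begin{lemma}\label{lem-Y}
For $0<z<e^{-1}$,
\begin{equation}\label{Y}
Y_0(z)=\frac{\kappa_0^3}{1-\kappa_0^2}+R(z)<\frac{\kappa_1^3}{\kappa_1^2-1},\qquad
R(z):=\frac1\pi\int_\R\frac{zk^2\,dk}{z+k^2e^{k^2}}\le\frac z{\sqrt\pi}.
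\end{equation}
\end{lemma}
\begin{proof}
By \eqref{rec}, $Y_0=\frac1\pi\int_\R\zeta^2\omega(\zeta)(1-\omega(\zeta))^{-1}dk$ with $\zeta=1+\I k$.
Move the line to the imaginary axis, where the integral equals $R(z)$.
By Lemma \ref{lem-strip} the only pole crossed is $\kappa_0$, with residue $\frac12\kappa_0^3/(1-\kappa_0^2)$.
This gives the equality. The bound on $R$ follows by dropping $z$ in the denominator.

Let $s=\log(\kappa_1/\kappa_0)$. Then $\kappa_1^2-\kappa_0^2=2s$, so
\begin{equation}\label{s}
\kappa_0^2=\frac{2s}{e^{2s}-1},\qquad\kappa_1^2=\frac{2s}{1-e^{-2s}},\qquad
\kappa_0^{-2}+\kappa_1^{-2}=\frac{\sinh2s}s>2.
\end{equation}
The last inequality means that $\kappa_0^2/(1-\kappa_0^2)<\kappa_1^2/(\kappa_1^2-1)$. Therefore
\[
\frac{\kappa_1^3}{\kappa_1^2-1}-\frac{\kappa_0^3}{1-\kappa_0^2}>
(\kappa_1-1)\frac{\kappa_1^2}{\kappa_1^2-1}=\frac{\kappa_1^2}{\kappa_1+1}>\frac12>R(z).\qedhere
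\]
\end{proof}

\begin{proposition}\label{prop-mon}(Monotonicity)
We have $\partial_\kappa\mathsf H>0$ for $(\kappa,L)\ne(1,0)$.
For each $L\ge0$ the function $\mathsf H(\cdot,L)$ is an increasing homeomorphism of $(0,\infty)$.
\end{proposition}
\begin{proof}
Put $v=\kappa^2+L\kappa/2\ge\kappa^2$. By \eqref{dH},
\[
\frac{\mathsf m}2\,\partial_\kappa\mathsf H=v-\frac{v-1}\kappa\,Y_L(z),
\]
which is positive if $v\le1$.
Let $v>1$. Then $z=\kappa^2e^{\kappa^2-2v}\le(\kappa^2/v)\,ve^{-v}$ and $\kappa_1(ve^{-v})=\sqrt v$.
The series $Y_0$ has positive coefficients and no constant term. So \eqref{cn} and \eqref{Y} give
\[
Y_L(z)\le Y_0(z)\le\frac{\kappa^2}v\,Y_0(ve^{-v})<\frac{\kappa^2\sqrt v}{v-1}\le\frac{\kappa v}{v-1},
\]
and again $\partial_\kappa\mathsf H>0$.
Finally, $\mathsf H=\kappa^2+L\kappa+2\log(1+W_1/\kappa)$ tends to $0$ as $\kappa\to0$ and to $\infty$ as $\kappa\to\infty$.
\end{proof}

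For $H>0$ we denote by $\kappa(H,L)$ the solution of $\mathsf H(\kappa,L)=H$. It is continuous in $(H,L)$.

\subsection{Positive heights}

\begin{theorem}\label{th-L}(Uniqueness: $H>0$, $L>0$)
For $H>0$ and $L>0$, problem \eqref{var} has exactly one minimizer, and
\begin{equation}\label{Phi}
\Phi(H,L)=\mathsf A(\kappa(H,L),L).
\end{equation}
\end{theorem}
\begin{proof}
Let $u=(\rho,h)$ be a minimizer. Then $m>0$ and $\rho\ge0$.
We first show, by polarization (see \cite{BS00} for this technique), that $h(x)\ge h(-x)$ for $x>0$.

For a function $f$ of $x$ let $f^e$ and $f^o$ be its even and odd parts, restricted to $x>0$.
Let $f^*$ be the function whose parts are $f^e$ and $|f^o|$.
Thus $f^*$ takes the larger of the values $f(\pm x)$ on the right and the smaller on the left.
For $u^*=(\rho^*,h^*)$ we have $\A(u^*)=\A(u)$ and $e^{h^*}=(e^h)^*$.

Convolution with $G_t$ acts on even and odd parts through the kernels $G_t(x-y)\pm G_t(x+y)$, which are positive for $x,y>0$.
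Also $(\rho f)^e=\rho^ef^e+\rho^of^o$ and $(\rho f)^o=\rho^of^e+\rho^ef^o$.
Hence \eqref{K} represents $q(1,L)=q^e(1,L)+q^o(1,L)$ as a sum of integrals, with positive kernels, of products of $\rho^e$, $\rho^o$, $(e^h)^e$ and $(e^h)^o$.
Passing to $u^*$ replaces each factor by its absolute value, so no term decreases.
The term without $\rho$ increases strictly unless $(e^h)^o\ge0$.
If $F(u^*)>H$, then $F(\theta u^*)=H$ for some $\theta\in(0,1)$, which contradicts minimality.
So $(e^h)^o\ge0$, as claimed.

It follows that $g_+\le g_-$. By \eqref{lap}, $a_+\ge a_-$ on $(0,\infty)$, and thus $\kappa_+\le\kappa_-$.
By \eqref{kpm}, $\omega(\kappa_-)=e^{-2L\kappa_-}<1$.
Therefore $\kappa_-$ lies strictly between the two positive roots of $\omega=1$, and $\kappa_+$ must be the smaller root.
So $u$ is principal.
By Propositions \ref{prop-princ} and \ref{prop-mon}, $\kappa_-=\kappa(H,L)$ and \eqref{Phi} holds.
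Uniqueness follows from Proposition \ref{prop-trace}.
\end{proof}

\begin{theorem}\label{th-main}(Symmetry breaking: $H>0$, $L=0$)
Let $L=0$, $H>0$ and $\kappa=\kappa(H,0)$. Then \eqref{Phi} holds, and
\begin{enumerate}[(i)]
\item if $H\le H_c$, problem \eqref{var} has exactly one minimizer, which is even in $x$;
\item if $H>H_c$, it has exactly two minimizers. They are mirror images of each other, and
\[
h(+\infty)-h(-\infty)=\pm\Delta(H),\qquad \Delta(H):=\kappa_1^2-\kappa_0^2>0,
\]
where $\kappa_0<\kappa_1=\kappa$ correspond to $z=\kappa^2e^{-\kappa^2}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Step 1: the candidates.
Let $u$ be a minimizer. By \eqref{kpm}, $\kappa_\pm\in\{\kappa_0,\kappa_1\}$, and $\mu=\kappa_0$.
The reflection exchanges $\kappa_+$ and $\kappa_-$.
So either $u$ or its mirror image is principal, or else $\kappa_+=\kappa_-=\kappa_1>1$.
In the last case we call $u$ exceptional.
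By \eqref{action} and \eqref{Ij}, an exceptional point has the multiplier, height and action
\[
\tilde m(z)=2\kappa_1-\kappa_0+W_1,\quad \tilde H(z)=\log\frac{\tilde m^2}z,\quad
\tilde A(z)=\frac23(2\kappa_1^3-\kappa_0^3)+2W_3 .
\]
We regard these as functions of $z\in(0,e^{-1}]$.
Since $d\kappa_j/d\ell=\frac12\kappa_j/(1-\kappa_j^2)$, Lemma \ref{lem-Y} gives
\[
\frac{d\tilde A}{d\ell}=\tilde m\,\frac{d\tilde H}{d\ell}
=\frac{2\kappa_1^3}{1-\kappa_1^2}-\frac{\kappa_0^3}{1-\kappa_0^2}+Y_0
=R-\frac{2\kappa_1^3}{\kappa_1^2-1}<0 .
\]
At $z=e^{-1}$ we have $\tilde H=H_c$ and $\tilde A=\mathsf A(1,0)$.
As $z\to0$ we have $\tilde H=\kappa_1^2+O(1)$ and $\tilde A\sim\frac43\kappa_1^3$.
Thus exceptional points can occur only for $H>H_c$.
Their action is a continuous function $\Phi_{\rm ex}(H)$, with $\Phi_{\rm ex}'=\tilde m$ and
\begin{equation}\label{ex}
\Phi_{\rm ex}(H)\sim\tfrac43H^{3/2},\qquad H\to\infty.
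\end{equation}
In the other cases the action is $\Phi_{\rm pr}(H):=\mathsf A(\kappa(H,0),0)$, and $\Phi_{\rm pr}'=\mathsf m$ by \eqref{dA}.

If $H\le H_c$, then $\kappa\le1$, and the only possibility is $\kappa_+=\kappa_-=\kappa$.
By Proposition \ref{prop-trace} the minimizer is unique, and hence even. This proves (i).

Step 2: $\Phi_{\rm ex}>\Phi_{\rm pr}$ on $(H_c,\infty)$.
On the principal branch we now have $\kappa=\kappa_1(z)$.
For the same $z<e^{-1}$ we get $\tilde m-\mathsf m=\kappa_1-\kappa_0>0$, so $\tilde H>\mathsf H$.
Both heights decrease in $z$.
Therefore, for the same $H$, the exceptional branch has the larger $z$, and hence the larger multiplier $(ze^H)^{1/2}$.
So $\Phi_{\rm ex}'>\Phi_{\rm pr}'$, while the two functions agree at $H_c$.

Step 3: the choice of the branch.
The function $\Phi(\cdot,0)$ is continuous, and at each $H>H_c$ it equals $\Phi_{\rm ex}$ or $\Phi_{\rm pr}$.
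By Step 2 it equals the same one of them on the whole interval $(H_c,\infty)$.
Take $\rho=0$ and $h(x)=v\min(\max(x,0),v)$ with large $v$.
This pair has the action $v^3/2$ and the height
\[
H_v\ge v^2+\log\int_v^{v+1}G_1(x)\,dx=\tfrac34v^2-O(v).
\]
Hence $\limsup_{v\to\infty}\Phi(H_v,0)H_v^{-3/2}\le\frac12(4/3)^{3/2}<\frac43$.
In view of \eqref{ex}, $\Phi(\cdot,0)=\Phi_{\rm pr}$, and no minimizer is exceptional.

Thus for $H>H_c$ a minimizer has $(\kappa_+,\kappa_-)=(\kappa_0,\kappa_1)$ or $(\kappa_1,\kappa_0)$, with $\kappa_1=\kappa$.
Each pair gives at most one minimizer. Both occur, because the mirror image of a minimizer is a minimizer.
Applying \eqref{trace} to $u$ and to its mirror image, we get
\[
\frac{a_+(\lambda)}{a_-(\lambda)}=\frac{\lambda^2-\kappa_+^2}{\lambda^2-\kappa_-^2}.
\]
At $\lambda=0$ the left-hand side equals $q_-/q_+$.
So $h(+\infty)-h(-\infty)=2\log(\kappa_-/\kappa_+)=\kappa_-^2-\kappa_+^2$.
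\end{proof}

We put $\Delta(H)=0$ for $0<H\le H_c$.

\begin{corollary}\label{cor}(Singularities of the rate function)
Let $\gamma=\frac73-R(e^{-1})\approx2.238$.
\begin{enumerate}[(i)]
\item $\Phi$ is smooth for $H>0$, $L\ne0$.
The function $\Phi(\cdot,0)$ is $C^1$ on $(0,\infty)$ and smooth there except at $H_c$, where
\[
\partial_H^2\Phi(H_c-,0)=\frac{m_c}2,\qquad \partial_H^2\Phi(H_c+,0)=\frac{m_c}2-\frac{m_c^2}{2\gamma}.
\]
\item $\Delta(H)^2\sim8m_c\gamma^{-1}(H-H_c)$ as $H\downarrow H_c$.
\item $\partial_L\Phi(H,0\pm)=\mp\Delta(H)/2$ for $H>0$. So $\Phi(H,\cdot)$ has a corner at $L=0$ exactly when $H>H_c$.
\end{enumerate}
\end{corollary}
\begin{proof}
Smoothness follows from \eqref{Phi} and Proposition \ref{prop-mon}, and $\partial_H\Phi=\mathsf m$ is continuous.
Let $L=0$. From $2\log\mathsf m=H+\ell$ and \eqref{dH} we get
\[
\partial_H^2\Phi=\frac{\mathsf m}2\Bigl(1+\frac{d\ell}{dH}\Bigr),\qquad
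\mathsf m\,\frac{dH}{d\ell}=\frac{\kappa^3}{1-\kappa^2}+\frac{\kappa_0^3}{1-\kappa_0^2}+R(z).
\]
For $\kappa=\kappa_0\uparrow1$ the last expression tends to $+\infty$.
For $\kappa=\kappa_1\downarrow1$ it tends to $-\gamma$, because by \eqref{s}
\[
\frac{\kappa_1^3}{\kappa_1^2-1}=\frac1s+\frac76+O(s),\qquad\frac{\kappa_0^3}{1-\kappa_0^2}=\frac1s-\frac76+O(s).
\]
This proves (i). Since $\Delta=2s$ and $\ell+1\sim-s^2/2$, it also gives (ii).

By \eqref{dA}, $\partial_L\Phi=W_2-\kappa^2/2$ for $L>0$.
By \eqref{en} this expression is continuous up to $L=0$.
Lagrange's inversion formula gives $W_2(z,0)=\frac12\sum_{n\ge1}n^{n-1}z^n/n!=\kappa_0^2/2$, and (iii) follows.
\end{proof}

\begin{remark}(Comments on Theorem \ref{th-main})
\begin{enumerate}[(i)]
\item The transition takes place when the real zeros $\kappa_0$ and $\kappa_1$ of $1-\omega$ collide.
After the collision one spectral function keeps the smaller zero, and the other takes the larger one.
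The exceptional branch, on which both take the larger zero, corresponds to the symmetric continuation of \cite{KL17,KL22}.
We did not need to know whether it consists of actual critical points.
\item For $L=0$ our formulas give $\Phi\sim\frac23H^{3/2}$ as $H\to+\infty$ and $\Phi\sim\frac4{15\pi}|H|^{5/2}$ as $H\to-\infty$.
These are the tails predicted in \cite{JKM16,KL17}.
\item For $H<0$ and $L\ne0$ we prove uniqueness, but we give no explicit formula for $\Phi$.
\end{enumerate}
\end{remark}

\section{Short-time large deviations}\label{ldp}

We equip $C(\R)$ with the topology of locally uniform convergence, and write LDP for the large deviation principle.
We use the following form of the Freidlin--Wentzell theorem of Lin and Tsai. It is obtained from theirs by a linear change of time and by restriction to the final time.

\begin{lemma}\label{lem-LT}\cite{LT21}
Let $Z_\varepsilon$ solve $\partial_tZ_\varepsilon=\partial_x^2Z_\varepsilon+\sqrt{2\varepsilon}\,\xi Z_\varepsilon$ with $Z_\varepsilon(0,\cdot)=\delta_0$.
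As $\varepsilon\to0$, $Z_\varepsilon(1,\cdot)$ satisfies the LDP in $C(\R)$ with speed $\varepsilon^{-1}$ and the good rate function
$f\mapsto\inf\{\frac14\|\rho\|_{L^2}^2:\ K_\rho(1,\cdot\,;0,0)=f\}$.
\end{lemma}

\begin{theorem}\label{th-ldp}(Stationary KPZ equation)
Let $\mathsf h$ solve \eqref{kpz} and let $T\to0$.
\begin{enumerate}[(i)]
\item $\mathsf h(T,L\sqrt T)$ satisfies the LDP with speed $T^{-1/2}$ and the good rate function $\Phi(\cdot,L)$.
\item Let $H>0$ and condition on $\mathsf h(T,L\sqrt T)\ge H$.
If $L\ne0$ or $H\le H_c$, then $B(\sqrt T\,\cdot)$ converges in probability in $C(\R)$ to the profile $h$ of the unique minimizer.
If $L=0$ and $H>H_c$, its law converges to $\frac12(\delta_{h(\cdot)}+\delta_{h(-\cdot)})$, where $h$ is the profile of either minimizer.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\varepsilon=\sqrt T$.
After parabolic scaling, the fundamental solution of the stochastic heat equation is the Wiener chaos series \eqref{K} with $\sqrt{2\varepsilon}\,\xi$ in place of $\rho$.
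Reversing time in this series, we see that $(B(\sqrt T\,\cdot),e^{\mathsf h(T,L\sqrt T)})$ has the law of $(\sqrt\varepsilon B,Q)$, where
\[
Q=\int_\R Z_\varepsilon(1,y-L)\,e^{\sqrt\varepsilon B(y)}\,dy
\]
and $Z_\varepsilon$ is independent of $B$.
By Lemma \ref{lem-LT} and Schilder's theorem, $(\sqrt\varepsilon B,Z_\varepsilon(1,\cdot))$ satisfies the LDP with the sum of the two rate functions.

Let $Q_r$ be the same integral over $|y|\le r$. It is a continuous function of this pair.
By \eqref{two}, $Q_r\to Q$ uniformly on the level sets of the rate function.
Fix $N>0$ and let $k=N/\varepsilon$.
Hypercontractivity and \eqref{bn} give
\[
\|Z_\varepsilon(1,y)\|_{L^k}\le G_1(y)\sum_n(2N)^{n/2}b_n,
\]
while $\|e^{\sqrt\varepsilon B(y)}\|_{L^k}=e^{N|y|/2}$.
So for every $\delta>0$ and all large $r$ we have $\|Q-Q_r\|_{L^k}\le\delta/e$, uniformly in small $\varepsilon$.
Thus $\mathbb P(|Q-Q_r|>\delta)\le e^{-N/\varepsilon}$.
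Since $N$ is arbitrary, the $Q_r$ are exponentially good approximations of $Q$.

These are the assumptions of the extended contraction principle \cite[Theorem 4.2.23]{DZ}.
It shows that $(\sqrt\varepsilon B,\log Q)$ satisfies the LDP with the good rate function
\[
\mathcal J(h,H)=\inf\{\A(\rho,h):\ F_L(\rho,h)=H\}.
\]
Here we used that $Q>0$ almost surely and on the level sets. This gives (i).

The function $\Phi(\cdot,L)$ is continuous and strictly increasing on $(0,\infty)$.
Hence $\varepsilon\log\mathbb P(\log Q\ge H)\to-\Phi(H,L)$.
Let $\mathcal U$ be an open neighborhood of the set of minimizing profiles.
The infimum of the good rate function $\mathcal J$ over the closed set $\mathcal U^c\times[H,\infty)$ is attained or infinite, so it exceeds $\Phi(H,L)$.
Thus the conditional probability of $\mathcal U$ tends to one.
Now (ii) follows from Theorems \ref{th-L} and \ref{th-main}; for $L=0$ the two weights are equal by symmetry.
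\end{proof}

\appendix
\section{Parabolic estimates}\label{AppA}

\begin{proof}[Proof of Proposition \ref{prop-F}]
We have $G_t^2=(8\pi t)^{-1/2}G_{t/2}$. By the Dirichlet integral, the kernel of the $n$-th term of \eqref{K} has the $L^2$ norm
\begin{equation}\label{bn}
b_n(t-s)^{n/4}G_{t-s}(x-y),\qquad b_n^2=\frac{8^{-n/2}\sqrt\pi}{\Gamma(\frac{n+1}2)}.
\end{equation}
So the series converges absolutely for all $\rho\in L^2$.
It equals $G_{t-s}(x-y)\,\mathbb E\exp\int_s^t\rho(\tau,X_\tau)\,d\tau$, where $X$ is the Brownian bridge with generator $\partial_x^2$ from $(s,y)$ to $(t,x)$.
By the Cauchy--Schwarz inequality $K_\rho K_{-\rho}\ge G^2$. Therefore
\begin{equation}\label{two}
C^{-1}G_{t-s}(x-y)\le K_\rho(t,x;s,y)\le CG_{t-s}(x-y),\qquad|h(y)|\le C|y|^{1/2},
\end{equation}
uniformly on bounded subsets of $\mathcal X$.
The bridge representation and H\"older's inequality show that $F$ is convex.

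The power series of $e^F$ converges uniformly on bounded subsets of the complexification of $\mathcal X$.
So $F$ is smooth, and termwise differentiation gives
\begin{equation}\label{dF}
e^{F(u)}dF(u)[\dot\rho,\dot h]=\iint K_\rho(1,L;t,x)\,q\,\dot\rho\,dx\,dt+\int K_\rho(1,L;0,y)\,e^{h}\,\dot h\,dy.
\end{equation}
In particular $\nabla F\ne0$.
If $u_j\to u$ weakly, then $h_j\to h$ pointwise and $\rho_j^{\otimes n}\to\rho^{\otimes n}$ weakly.
Hence $F(u_j)\to F(u)$ by dominated convergence.

Since $F(a\mathbf 1_{\{|x|<r\}},0)\to a$ as $r\to\infty$, the functional $F$ takes all real values.
Weak continuity now gives the existence of minimizers and the lower semicontinuity of $\Phi(\cdot,L)$.
Since $\nabla F\ne0$, the map $F$ is open, which gives upper semicontinuity.
For the same reason the Lagrange multiplier rule applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-EL}]
By \eqref{dF}, the equation $u=m\nabla F(u)$ means that $\rho=2pq$ and that $\int h'\dot h'=\int w\dot h$ whenever $\dot h(0)=0$.
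This gives the formula for $h'$ in \eqref{hprime}, and $\int w=m$ by the definition of $F$.
Both $\rho$ and $h$ have the sign of $m$, and so does $H$, by the bridge representation.

By \eqref{two}, $w$ has Gaussian decay. Hence so does $h'$, and $h$ is bounded.
Then \eqref{two} shows that $q$ is bounded and that $|p|+|\rho|\le CG_{1-t}(x-L)$.
The series \eqref{K} yields the Duhamel formulas
\begin{align*}
q(t)&=G_t*e^h+\int_0^tG_{t-s}*(\rho q)(s)\,ds,\\
p(t)&=me^{-H}G_{1-t}(\cdot-L)+\int_t^1G_{s-t}*(\rho p)(s)\,ds.
\end{align*}
The first integrand is bounded by $CG_{1+t-2s}(x-L)\le C(1-s)^{-1/2}e^{-(x-L)^2/8}$.
The second is bounded by $C(1-s)^{-1/2}G_{1-t}(x-L)$.
This gives the continuity of $p$ and $q$, the bound on $q-q_\pm$, and the behavior of $p$ as $t\to1$.
Differentiating the first formula, we get
\[
|q_x-G_t*(e^h)'|\le C\int_0^t(t-s)^{-1/2}(1-s)^{-1/2}ds\le Ct^{1/4}(1-t)^{-1/4},
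\]
which completes Item 4.

Finally, $(p,q)$ solves \eqref{nls} in the sense of distributions and is bounded for $t$ away from $1$.
The functions $p$, $q-q_\pm$, $pq^2$ and $p^2q$ are $O(e^{-cx^2})$ as $x\to\pm\infty$.
Repeated use of the interior estimates for the heat equation gives smoothness and the same decay for all derivatives.
\end{proof}

\section{Recovery of the noise from the initial profile}\label{AppB}

\begin{proposition}\label{prop-uniq}
Two critical points with $m\ne0$, the same $L$ and the same $h$ coincide.
\end{proposition}
\begin{proof}
This is a uniqueness statement of the type studied in \cite{AN63}; we give a direct proof.
Both points have $q(0)=e^h$ and $p(0)=-h''e^{-h}$ for $x\neq0$.
The difference $y$ of the two pairs $(q,p)$ belongs to $C([0,1);L^2)$ and vanishes at $t=0$.
Fix $t_*<1$. By \eqref{nls}, on $(0,t_*]$ we have
\[
y'=Dy+f,\qquad D=\operatorname{diag}(\partial_x^2,-\partial_x^2),\qquad\|f\|_{L^2}\le C\|y\|_{L^2}.
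\]
Suppose that $y(t_0)=0$, and let $t_1=\min(t_*,t_0+\frac1{2C})$.
Split $y$ by the spectral projections of the self-adjoint operator $D$ onto $(-\infty,N]$ and $(N,\infty)$.
Integrate the first part forward from $t_0$ and the second backward from $t_1$. For $t_0\le t\le t_1$ this gives
\[
e^{-Nt}\|y(t)\|\le e^{-Nt_1}\|y(t_1)\|+C\int_{t_0}^{t_1}e^{-Ns}\|y(s)\|\,ds.
\]
Hence $\|y(t)\|\le2e^{-N(t_1-t)}\|y(t_1)\|$.
Letting $N\to\infty$, we get $y=0$ on $[t_0,t_1]$.
Finitely many such steps cover $[0,t_*]$. So the two functions $\rho=2pq$ coincide.
\end{proof}

\end{document}
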